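\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times,cite}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{rem}[thm]{\sc Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dx}{\;{\rm d}x}
\newcommand{\dt}{\;{\rm d}t}
\newcommand{\dmu}{\;{\rm d}\mu}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\dH}{\;{\rm d}\Hd}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cPsi}{c_\Psi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{{\bf 1}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\dist}{\operatorname{dist}}
\def\epsilon{\varepsilon}

\begin{document}
\title{On the sharp interface limit of crystalline phase field models
for crystal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
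We determine the sharp interface limit of a phase field model for
solidification whose anisotropy is an arbitrary norm, for example a
crystalline one. The result holds in every space dimension, globally in time
and for all initial data of bounded energy. The diffuse interfaces concentrate
with integer multiplicity on rectifiable hypersurfaces. These solve a
Brakke-type varifold formulation of the Stefan problem with crystalline
Gibbs--Thomson law, kinetic undercooling and a bounded driving force. In
particular, an integral crystalline Brakke flow starts from every set of finite
perimeter. We assume neither convergence of the energies nor absence of
fattening.
\end{abstract}

\section{Introduction} \label{sec:1}
The anisotropic Allen--Cahn equation
\begin{equation} \label{eq:AC}
\epsilon\,\partial_t u = \epsilon\,\nabla\,.\,A'(\nabla u)
- \epsilon^{-1}\,\Psi'(u)
\end{equation}
describes a diffuse phase boundary of thickness $O(\epsilon)$ whose energy
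depends on its orientation. Coupled to a heat equation, it is a standard tool
for the computation of crystal growth, see \cite{Kobayashi93,BGN13,BGN14}. We
work on the torus $\Omega=\R^d/\mathbb{Z}^d$, $d\ge2$, where (\ref{eq:AC}) is a
gradient flow of
\[
\mathcal{E}_\gamma(u) := \int_\Omega \epsilon\,A(\nabla u)
+ \epsilon^{-1}\,\Psi(u)\dx\,,\qquad A:=\tfrac12\,\gamma^2\,.
\]
Here $\Psi$ is the obstacle potential,
\[
\Psi(s):=\begin{cases}\frac12\,(1-s^2) & |s|\le1\,,\\ \infty & |s|>1\,,
\end{cases}\qquad
\cPsi:=\int_{-1}^1\sqrt{2\,\Psi(s)}\;{\rm d}s=\tfrac\pi2\,,
\]
and the anisotropy $\gamma$ is a norm on $\R^d$, with dual norm $\gamma^\circ$.
One calls $\gamma$ crystalline if the Wulff shape $\{\gamma^\circ\le1\}$ is a
polytope. Then $A$ is neither differentiable nor strictly convex, and $A'$, like
$\Psi'$, has to be read as a subdifferential.

Barrett, Garcke and N\"urnberg \cite{BGN13} found linear schemes that are stable
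for nearly crystalline anisotropies such as
\begin{equation} \label{eq:delta}
\gamma^{(\delta)}(p)=\sum_{j=1}^d
\left[\delta^2\,|p|^2+(1-\delta^2)\,p_j^2\right]^{\frac12},\qquad 0<\delta\ll1\,,
\end{equation}
and used them to compute facets that form and break, and crystals that
disappear. To read such computations as statements about sharp interfaces, one
needs a limit $\epsilon\to0$ that persists beyond singularities and does not
deteriorate as $\delta\to0$.

We study this limit for the solidification model
\begin{subequations} \label{eq:PF}
\begin{alignat}{2}
\partial_t\,(w+P(u)) &= \Delta\,w &&\mbox{in }\Omega_T:=\Omega\times(0,T)\,,
\label{eq:PFa}\\
\epsilon\,\partial_t u &\in \epsilon\,\nabla\,.\,\partial A(\nabla u)
-\epsilon^{-1}\,\partial\Psi(u)+P'(u)\,g(w)\qquad&&\mbox{in }\Omega_T\,,
\label{eq:PFb}
\end{alignat}
\end{subequations}
where $w$ is a temperature and $P(s):=\frac14\,(2+3\,s-s^3)$. The driving force
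$g\in C^1(\R)$ is assumed to satisfy, for some $\Lambda\ge1$,
\begin{equation} \label{eq:g}
|g|\le\Lambda\,,\qquad 0\le g'\le\Lambda\,.
\end{equation}
Examples are the arctangent of Kobayashi's model \cite{Kobayashi93}, a linear
law that is cut off outside an arbitrarily large interval, and $g=0$, which
gives (\ref{eq:AC}). The formal limit of (\ref{eq:PF}) is the Stefan problem
\begin{subequations} \label{eq:St}
\begin{alignat}{2}
\partial_t\,(w+\chi) &= \Delta\,w &&\mbox{in }\Omega_T\,,\label{eq:Sta}\\
\frac{\mathcal{V}}{\gamma(\nu)} &= \kappa_\gamma-\cPsi^{-1}\,g(w)\,,\qquad
\kappa_\gamma=-\nabla_s\,.\,z\,,\quad z\in\partial\gamma(\nu)\qquad
&&\mbox{on }\Gamma_t\,.\label{eq:Stb}
\end{alignat}
\end{subequations}
Here $\chi(\cdot,t)$ is the characteristic function of the liquid phase
$\Omega_+(t)$. The interface $\Gamma_t$ has the unit normal $\nu$, which points
into $\Omega_+(t)$, and the normal velocity $\mathcal{V}$. On a facet the
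Cahn--Hoffman field $z$ is not determined by $\nu$, which makes the crystalline
curvature $\kappa_\gamma$ nonlocal.

Our main result, Theorem~\ref{thm:main}, justifies this limit for every norm
$\gamma$. The anisotropy may depend on $\epsilon$, so that in (\ref{eq:delta})
one can let $\delta\to0$ at any rate. Along a subsequence, the energy densities
converge for almost every $t$ to
\[
\mu_t=\cPsi\,\theta\,\gamma(\nu)\,\Hd\llcorner\Gamma_t\,,\qquad
\Gamma_t\mbox{ rectifiable}\,,\quad\theta\in\mathbb{N}\,,
\]
and the limit satisfies (\ref{eq:Sta}), a varifold form of (\ref{eq:Stb}), and a
localized energy inequality in the spirit of Brakke \cite{Brakke78}. We obtain
in this way global weak solutions of (\ref{eq:St}) for arbitrary initial sets of
finite perimeter.

Three tools of the isotropic theory are missing. There is no monotonicity
formula, there is no $C^1$ estimate on the scale $\epsilon$, and the normals do
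not converge. To see the last point, let $\gamma(p)=|p_1|+|p_2|$, let $\sigma$ be
a periodic function with slopes $\pm\frac12$, and set
\begin{equation} \label{eq:stair}
r(x)=\tfrac12\,(x_1+x_2)+\eta\,\sigma((x_1-x_2)/\eta)\,.
\end{equation}
Then $u=\sin(r/\epsilon)$, continued by $\pm1$ for $|r|>\frac\pi2\,\epsilon$, is
a steady state of (\ref{eq:AC}) in $\R^2$ with $z=(1,1)$. As $\epsilon,\eta\to0$
the interface converges to a diagonal line, while the normals only take the
values $(1,0)$ and $(0,1)$. Such corrugations are familiar from Taylor's
crystalline varifolds \cite{Taylor78}, and our formulation of (\ref{eq:Stb})
averages over them. For interfaces that are regular in the sense of Bellettini,
Novaga and Paolini \cite{BNP01} it implies the usual law, see
Lemma~\ref{lem:regular}.

We replace the monotonicity formula by a bound on the volume of tubes around the
diffuse interface, whose proof uses only the monotonicity and homogeneity of
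$A'$. Integer multiplicity rests on two observations. Along lines in a
Cahn--Hoffman direction the corrugations are invisible, and the tangential
stress that they create is nilpotent, and hence small in suitable coordinates.

We now place the result in the literature. For $\gamma=|\cdot|$ and smooth
potentials, convergence to Brakke flow is due to Ilmanen \cite{Ilmanen93},
integer multiplicity to Hutchinson and Tonegawa \cite{HT00,Tonegawa03}, and the
coupled problem was treated by Soner \cite{Soner95}. For (\ref{eq:AC}),
comparison arguments locate the interface as long as it does not fatten, see
\cite{ElliottS96} and, for estimates that allow crystalline limits,
\cite{BellettiniN00,GOS06}. Crystalline curvature flow itself is well posed up
to fattening \cite{CMP17,CMNP19,GigaP18}. These results do not describe the
limit of the energy, and the system (\ref{eq:PF}) has no comparison principle.
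For smooth uniformly convex $\gamma$, Laux, Stinson and Ullrich \cite{LSU22}
pass to the limit in the Allen--Cahn equation assuming convergence of the
energies, and De Rosa and Pigati \cite{DeRosaP25} obtain integral varifolds from
critical points of bounded Morse index. Antonini, De Rosa, Morini and Stuvard
\cite{ADMS26} treat general norms by elliptic regularization under a
non-fattening assumption. Density bounds for anisotropic varifolds have recently
been derived from Michael--Simon inequalities \cite{FT26,DGPR26}, which we do not
use. Weak solutions of the Stefan problem without kinetic undercooling were
constructed in \cite{Luckhaus90} and, for smooth anisotropies, in
\cite{GarckeS11}. For crystalline growth of special shapes see \cite{GigaR02}. We
are not aware of an earlier unconditional result on the limit of the energy, or
of a global sharp interface limit for a coupled system, in the crystalline case.

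Several ideas in the proof have predecessors. The distance to the interface is
used as a supersolution in \cite{ESS92,CMP17}. Lemma~\ref{lem:two} is a two-point
form, cf.\ \cite{AndrewsX19}, of Modica's inequality \cite{Modica85}.
Lemma~\ref{lem:rank} extends to all norms the rank property behind the atomic
condition of \cite{DDG18}, and rectifiability then comes from \cite{ADHR19}. The
counting of layers follows the pattern of \cite{Allard86,HT00,DeRosaP25}, with a
variant of Allard's strong constancy lemma.

Section~\ref{sec:2} describes the stresses that a norm can generate.
Section~\ref{sec:3} contains the estimates for (\ref{eq:PF}), and
Section~\ref{sec:4} the proof of integer multiplicity. The main theorem and its
consequences follow in Section~\ref{sec:5}.

\section{Cahn--Hoffman Stresses} \label{sec:2}
We write $(p\otimes z)\,q=(z\,.\,q)\,p$, and take the divergence of a matrix row
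by row. The pairs of a normalized normal and one of its Cahn--Hoffman vectors
form the compact set
\[
\Sigma:=\{(p,z)\in\R^d\times\R^d:\gamma(p)=\gamma^\circ(z)=p\,.\,z=1\}\,.
\]
Integration with respect to a measure $\pi$ on $\Sigma$ is denoted by
$\av{\cdot}$.

\begin{lem} \label{lem:rank}
Let $\pi\ge0$ be a measure on $\Sigma$ of mass at most one, and let
$M:=\av{p\otimes z}$. Then $\dim\ker(I-M)\le1$. If $M\,\nu=\nu$ for a unit
vector $\nu$, then $\pi$ is a probability measure. Moreover, once $(p,z)$ has
been replaced by $(-p,-z)$ wherever $z\,.\,\nu<0$, it holds that
\begin{equation} \label{eq:face}
\av{p}=\frac{\nu}{\gamma(\nu)}\,,\qquad\mbox{and}\qquad
z\in\partial\gamma(\nu)\,,\quad
p\,.\,z_0=1\quad\forall\ z_0\in\partial\gamma(\nu)
\quad\mbox{on }\operatorname{supp}\pi\,.
\end{equation}
\end{lem}
\begin{proof}
If $M\,q=q\ne0$, then
$\gamma(q)\le\av{|z\,.\,q|}\le\av{1}\,\gamma(q)\le\gamma(q)$. Hence $\av{1}=1$,
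and $|z\,.\,q|=\gamma(q)$ on $\operatorname{supp}\pi$. For any such $z$ the
linear form $q\mapsto z\,.\,q$ is therefore injective on $\ker(I-M)$, which
bounds the dimension. After the change of signs we have $z\,.\,\nu=\gamma(\nu)$,
i.e.\ $z\in\partial\gamma(\nu)$, and $M\,\nu=\nu$ reads
$\gamma(\nu)\,\av{p}=\nu$. Finally, for $z_0\in\partial\gamma(\nu)$ the function
$p\,.\,z_0$ is at most one and has mean one.
\end{proof}

\begin{lem} \label{lem:tan}
Let $B$ be a vector valued measure on an open subset of $\R^k$ whose divergence
is a measure, and let $Y$ be a $C^1$ hypersurface. Then the normal component of
$B\llcorner Y$ vanishes.
\end{lem}
\begin{proof}
Locally $Y=\{\psi=0\}$ with $\psi\in C^1$ and $\nabla\psi\ne0$. For
$\varphi\in C^1_c$ the functions $\eta\,\varphi\arctan(\psi/\eta)$ tend to zero
uniformly as $\eta\to0$, while their gradients converge boundedly and pointwise
to $\one_Y\,\varphi\,\nabla\psi$. Hence
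$\int_Y\varphi\,\nabla\psi\,.\,{\rm d}B=0$.
\end{proof}

\begin{cor} \label{cor:rect}
Let $\mu\geq0$ be a finite measure on $\Omega$ with
\begin{equation} \label{eq:dens}
\limsup_{\rho\to0}\rho^{1-d}\,\mu(B_\rho(x))>0\qquad
\mbox{for $\mu$-a.e.\ }x\,.
\end{equation}
Let $(\pi_x)$ be a measurable family of measures as in Lemma~\ref{lem:rank},
and let $\nabla\,.\,[(I-M)\,\mu]$ be a measure that is absolutely continuous
with respect to $\mu$. Then $\mu$ is carried by a countably $(d-1)$-rectifiable
set $\Gamma$, $\mu\ll\Hd\llcorner\Gamma$, and $M\,\nu=\nu$ $\mu$-a.e., where
$\nu$ is the normal of $\Gamma$.
\end{cor}
\begin{proof}
We use \cite[Theorem~1.3]{ADHR19} for the operator
$(S,\sigma)\mapsto\nabla\,.\,S-\sigma$. It states the following. Let $S$ be a
$d\times d$ matrix valued measure with $\nabla\,.\,S=\sigma\ll|S|$, and let $N$ be
a Borel set of zero $(d-1)$-dimensional integral geometric measure. Then the
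kernel of ${\rm d}S/{\rm d}|S|$ has dimension at least two $|S|$-a.e.\ on $N$. By
Lemma~\ref{lem:rank}, $\mu$ thus vanishes on all such sets $N$, and in particular
$\mu\ll\Hd$. By (\ref{eq:dens}), $\mu$ is carried by a set of $\sigma$-finite
$\Hd$ measure. The purely unrectifiable part of this set has zero integral
geometric measure, by the Besicovitch--Federer projection theorem
\cite{Mattila95}. The last claim follows from Lemma~\ref{lem:tan}, applied to
the rows of $(I-M)\,\mu$.
\end{proof}

\section{Estimates Independent of the Anisotropy} \label{sec:3}
From now on $\epsilon\to0$ along a sequence, and $\gamma_\epsilon$ are norms that
converge locally uniformly to a norm $\gamma$. We set
$A_\epsilon:=\frac12\,\gamma_\epsilon^2$ and assume (\ref{eq:g}) together with
\begin{equation} \label{eq:data}
w_0\in H^1(\Omega)\,,\qquad u_{\epsilon,0}\in H^1(\Omega)\,,\qquad
\mathcal{E}_{\gamma_\epsilon}(u_{\epsilon,0})\le E_0\,.
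\end{equation}
Let $(u_\epsilon,w_\epsilon)$ solve (\ref{eq:PF}) with $A=A_\epsilon$ and these
initial data. We often drop the index $\epsilon$ on the solution, and $\epsilon$ is
always small. Constants $C$ may depend on $d$, $T$, $\Lambda$, $E_0$, $w_0$ and
$\gamma$, but not on $\epsilon$.

Expanding in Fourier series, one sees that (\ref{eq:PFa}) is equivalent to
\begin{equation} \label{eq:wrep}
w={\rm e}^{t\Delta}\,(w_0+P(u_{\epsilon,0}))+\mathcal{T}\,P(u)\,,
\end{equation}
where $\mathcal{T}$ is a causal bounded linear operator on $L^2(\Omega_T)$. So
(\ref{eq:PFb}) is a Lipschitz perturbation of the gradient flow of a convex
functional. By \cite{Brezis73} and a contraction argument it has a unique
solution $u\in H^1(0,T;L^2(\Omega))\cap L^\infty(0,T;H^1(\Omega))$, and
\begin{equation} \label{eq:EI}
\mathcal{E}_{\gamma_\epsilon}(u(t))+\int_0^t\!\!\int_\Omega
\epsilon\,|\partial_t u|^2=\mathcal{E}_{\gamma_\epsilon}(u_{\epsilon,0})
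+\int_0^t\!\!\int_\Omega f\,\partial_t u\,,\qquad f:=P'(u)\,g(w)\,.
\end{equation}
We introduce
\begin{gather*}
\alpha_\epsilon:=\epsilon^{\frac12}\,\gamma_\epsilon(\nabla u)\,,\qquad
\beta_\epsilon:=\epsilon^{-\frac12}\,\sqrt{1-u^2}\,,\qquad
e_\epsilon:=\tfrac12\,(\alpha_\epsilon^2+\beta_\epsilon^2)\,,\\
H_\epsilon:=f-\epsilon\,\partial_t u\,,\qquad
K_\epsilon(t):=1+\epsilon^{-1}\int_\Omega H_\epsilon^2\dx\,.
\end{gather*}
Thus $e_\epsilon$ is the energy density. As $|f|\le\Lambda\,\sqrt{1-u^2}$, it
follows from (\ref{eq:EI}) and Gronwall's lemma that
\begin{equation} \label{eq:bounds}
\sup_{t\in[0,T]}\int_\Omega e_\epsilon\dx
+\int_{\Omega_T}\epsilon\,|\partial_t u|^2+|f\,\partial_t u|
+\int_0^TK_\epsilon\dt\le C\,.
\end{equation}

\begin{lem} \label{lem:smooth}
Fix $\epsilon$, let the norms $\gamma^k$ converge locally uniformly to
$\gamma_\epsilon$, and let $(u^k,w^k)$ be the corresponding solutions with the
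same initial data. Then $u^k\to u$ and
$\gamma^k(\nabla u^k)\to\gamma_\epsilon(\nabla u)$ in $C([0,T];L^2(\Omega))$, and
$w^k\to w$ in $L^2(\Omega_T)$.
\end{lem}
\begin{proof}
The convergence of $u^k$ and $w^k$ follows from (\ref{eq:bounds}),
(\ref{eq:wrep}), compactness and uniqueness. Let $t_k\to t$. The right hand side
of (\ref{eq:EI}) for $u^k$ at time $t_k$ converges, and both terms on the left
are lower semicontinuous. Hence the $L^2$ norm of $\gamma^k(\nabla u^k(t_k))$
converges to that of $\gamma_\epsilon(\nabla u(t))$. By convexity, every weak
limit of these functions is at least $\gamma_\epsilon(\nabla u(t))$. So they
converge strongly.
\end{proof}

Our main result involves the solutions only through $u$, $w$, $\alpha_\epsilon$
and $\beta_\epsilon$. By Lemma~\ref{lem:smooth} and a diagonal argument we may
therefore assume that each $A_\epsilon$ is smooth, with a positive definite
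Hessian, away from the origin. No ellipticity constant will enter an estimate.
Difference quotients now give $u\in L^2(0,T;H^2(\Omega))$. The derivatives of $u$
vanish a.e.\ on $\{|u|=1\}$, so that a.e.\ in $\Omega_T$
\begin{equation} \label{eq:ell}
-\epsilon\,\nabla\,.\,A_\epsilon'(\nabla u)
=\epsilon^{-1}\,u\,\one_{\{|u|<1\}}+H_\epsilon\,.
\end{equation}
In particular, $\cL\,u:=\partial_t u-\nabla\,.\,A'_\epsilon(\nabla u)$ is bounded.
The De Giorgi--Nash theorem \cite{LSU68}, applied to $u$ and to its difference
quotients, shows that $u$ and $\nabla u$ are continuous for $t>0$.

Where $\nabla u\ne0$ we set
\[
p_\epsilon:=\frac{\nabla u}{\gamma_\epsilon(\nabla u)}\,,\qquad
z_\epsilon:=\gamma_\epsilon'(\nabla u)\,,\qquad
v_\epsilon:=-\frac{\partial_t u}{\gamma_\epsilon(\nabla u)}\,.
\]
These functions only occur multiplied by $\alpha_\epsilon^2$. Multiplying
(\ref{eq:ell}) with $\nabla u$ and with $\partial_t u$ gives
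\begin{align}
\nabla\,.\,S_\epsilon&=H_\epsilon\,\nabla u\,,\qquad
S_\epsilon:=e_\epsilon\,I-\alpha_\epsilon^2\,p_\epsilon\otimes z_\epsilon\,,
\label{eq:stress}\\
\partial_t e_\epsilon+\nabla\,.\,(\alpha_\epsilon^2\,v_\epsilon\,z_\epsilon)
&=-\epsilon\,|\partial_t u|^2+f\,\partial_t u\,,\label{eq:locE}
\end{align}
while testing it with $\zeta\,u$, $\zeta\in C^1(\Omega)$, gives
\begin{equation} \label{eq:layer}
\Big|\,\epsilon^{-1}\int_{\{|u|<1\}}\zeta\dx-2\int_\Omega\zeta\,e_\epsilon\dx\,\Big|
\le C\,\|\zeta\|_{C^1}\,\epsilon^{\frac12}\,K_\epsilon(t)\,.
\end{equation}
By (\ref{eq:locE}) and (\ref{eq:bounds}), $t\mapsto\int_\Omega\zeta\,e_\epsilon\dx$
is bounded in $W^{1,1}(0,T)$. Moreover, $|\nabla P(u)|\le C\,e_\epsilon$ and
$|\partial_tP(u)|\le\beta_\epsilon\,\epsilon^{\frac12}\,|\partial_t u|$. The
theorems of Helly and Arzel\`a--Ascoli thus provide a subsequence with
\begin{equation} \label{eq:conv}
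e_\epsilon(t)\dx\wto\mu_t\quad\forall\ t\in[0,T]\,,\qquad
P(u_\epsilon)\to\chi\,,\quad u_\epsilon\to2\,\chi-1
\quad\mbox{in }C([0,T];L^1(\Omega))\,.
\end{equation}
Here $\chi\in C^{\frac12}([0,T];L^1(\Omega))$, $\chi(t)$ is the characteristic
function of a set $\Omega_+(t)$, and $|\nabla\chi(t)|\le C\,\mu_t$. We write
$\mu:=\mu_t\otimes{\rm d}t$.

The next two lemmas use a change of the dependent variable. Let $\omega$ be a
positive, locally Lipschitz function, and let $r=R(u)$ with $R'=\epsilon/\omega$.
By the homogeneity of $A_\epsilon$ we have
$\cL\,r=R'(u)\,\cL\,u-R''(u)\,\gamma_\epsilon(\nabla u)^2$. Hence
\begin{equation} \label{eq:r}
\cL\,r=\frac{\omega'(u)}{\epsilon}\left(\gamma_\epsilon(\nabla r)^2-1\right)
+\frac{\omega(u)\,\omega'(u)+u+\epsilon\,f}{\epsilon\,\omega(u)}
\qquad\mbox{a.e.\ on }\{|u|<1\}\,.
\end{equation}
On $\{u=-1\}$ this holds with ``$\ge$'', and on $\{u=1\}$ with ``$\le$''. We also
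recall that $\gamma_\epsilon(\nabla\gamma_\epsilon^\circ(y))=1$ for $y\ne0$.

\begin{lem} \label{lem:two}
For all $x,y\in\R^d$ and $t\in[\epsilon,T]$ it holds that
\begin{equation} \label{eq:two}
|\arcsin u(x+y,t)-\arcsin u(x,t)|\le
\epsilon^{-1}\,\gamma_\epsilon^\circ(y)+C\,\epsilon^{\frac14}\,.
\end{equation}
\end{lem}
\begin{proof}
Let $\lambda:=(1+\epsilon^{\frac12})^{\frac12}$,
$\omega(s):=\lambda\,\sqrt{\lambda^2-s^2}$ and
$r:=\frac\epsilon\lambda\arcsin\frac u\lambda$. The last term in (\ref{eq:r})
equals $b(r)+f/\omega(u)$, where
\[
b(r):=-\frac{\lambda^2-1}{\epsilon\,\lambda}\,\tan\frac{\lambda\,r}\epsilon\,,
\qquad b'\le-\epsilon^{-\frac32}\,,\qquad\frac{|f|}{\omega(u)}\le\Lambda\,.
\]
Let $m(t):=\pi\,\epsilon\exp(-\epsilon^{-\frac32}\,(t-\frac\epsilon2))
+3\,\Lambda\,\epsilon^{\frac32}$, so that
$m'+\epsilon^{-\frac32}\,m=3\,\Lambda$. Suppose that
\[
r(x+y,t)-r(x,t)-\gamma_\epsilon^\circ(y)-m(t)
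\]
has a positive maximum over $x,y\in\R^d$ and $t\in[\frac\epsilon2,T]$. At the
maximum, $t>\frac\epsilon2$, $y\ne0$ and $u(x+y,t)>u(x,t)$. Varying the points
$x+y$ and $x$ separately shows that $\gamma_\epsilon(\nabla r)=1$ at both of
them.

We freeze $y$ and set $V:=r(\cdot+y,\cdot)-r-m$. Near $(x,t)$ we can use
(\ref{eq:r}) with ``$\le$'' for the first term and with ``$\ge$'' for the
second. As $r$ and $\nabla r$ are continuous, and as
$r(x+y,t)-r(x,t)>m(t)$, we obtain in a backward neighbourhood of $(x,t)$ that
\[
\partial_tV-\nabla\,.\,(B\,\nabla V)
\le-\epsilon^{-\frac32}\,m+\tfrac52\,\Lambda-m'=-\tfrac12\,\Lambda\,.
\]
Here $B$, an average of $A_\epsilon''$, is bounded and uniformly elliptic. By the
strong maximum principle $V$ is constant in a backward neighbourhood, which
contradicts this inequality. Hence
$r(x+y,t)-r(x,t)\le\gamma_\epsilon^\circ(y)+C\,\epsilon^{\frac32}$ for
$t\ge\epsilon$. It remains to note that
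$|\arcsin u-r/\epsilon|\le C\,\epsilon^{\frac14}$.
\end{proof}

\begin{cor} \label{cor:Modica}
For a.e.\ $t\ge\epsilon$ and all $\zeta\in C^1(\Omega)$ with $\zeta\ge0$ it holds
that
\begin{equation} \label{eq:Modica}
\int_\Omega\zeta\,(\alpha_\epsilon-\beta_\epsilon)^2\dx\le
\int_\Omega\zeta\,(\beta_\epsilon^2-\alpha_\epsilon^2)\dx
+C\,\|\zeta\|_{C^1}\,\epsilon^{\frac14}\,K_\epsilon(t)\,.
\end{equation}
\end{cor}
\begin{proof}
Let $\tilde u(x):=\sin\min_y\,[\arcsin u(x+y,t)
+\epsilon^{-1}\,\gamma_\epsilon^\circ(y)]$. Then
$\epsilon\,\gamma_\epsilon(\nabla\tilde u)\le\sqrt{1-\tilde u^2}$, and so
(\ref{eq:two}) gives
\[
|u-\tilde u|\le C\,\epsilon^{\frac14}\,,\qquad
\epsilon\,\gamma_\epsilon(\nabla\tilde u)\le\sqrt{1-u^2}+C\,\epsilon^{\frac14}\,.
\]
By (\ref{eq:layer}) we have $|\{|u|<1\}|\le C\,\epsilon\,K_\epsilon$, and hence also
$\int_\Omega|\nabla u|\dx\le C\,K_\epsilon$. We test (\ref{eq:ell}) with
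$\zeta\,(u-\tilde u)$ and use $A_\epsilon'(\nabla u)\,.\,\nabla\tilde u\le
\gamma_\epsilon(\nabla u)\,\gamma_\epsilon(\nabla\tilde u)$. This yields
\[
\int_\Omega\zeta\,\alpha_\epsilon\,(\alpha_\epsilon-\beta_\epsilon)\dx
\le C\,\|\zeta\|_{C^1}\,\epsilon^{\frac14}\,K_\epsilon\,,
\]
which is (\ref{eq:Modica}), since
$2\,\alpha\,(\alpha-\beta)=(\alpha-\beta)^2+\alpha^2-\beta^2$.
\end{proof}

The following bound on tubes takes the place of the monotonicity formula.

\begin{lem} \label{lem:tube}
For all $s\in(0,1)$ and $\rho>0$ it holds, with $C$ independent of $s$ and
$\rho$, that
\begin{equation} \label{eq:tube}
\limsup_{\epsilon\to0}\int_0^T
\big|\{x\in\Omega:\dist(x,\{|u_\epsilon(\cdot,t)|\le s\})<\rho\}\big|\dt
\le C\,\rho\,.
\end{equation}
\end{lem}
\begin{proof}
{\it Step 1: a diffuse distance function.} With $\omega_0(\tau):=\sqrt{1-\tau^2}$
let
\[
\omega(\tau):=\begin{cases}
[\omega_0(\tau)^2+\epsilon^2\,(\frac12-\tau)^2]^{\frac12}&-1\le\tau\le\frac12\,,\\
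\omega_0(\tau)-\epsilon\,(\tau-\frac12)&\frac12<\tau<s_\epsilon\,,
\end{cases}
\]
where $s_\epsilon<1$ is the simple zero of the last expression. Let
$R(\tau):=\epsilon\int_{1/2}^\tau\omega^{-1}$, continued by $+\infty$ for
$\tau\ge s_\epsilon$. Then $R$ is continuous with values in
$[-\pi\,\epsilon,\infty]$, we have $R(s)\le2\,\epsilon$ for small $\epsilon$, and
\begin{equation} \label{eq:Rlow}
R(\tau)\ge\epsilon\,(\arcsin\tau-\tfrac\pi6)\qquad\forall\ \tau\in[-1,1]\,.
\end{equation}
For $\tau\le\frac12$ it holds that $\omega_0\le\omega$ and
$\omega\,\omega'+\tau=-\epsilon^2\,(\frac12-\tau)\ge-\epsilon\,\omega$. For
$\tau>\frac12$ it holds that $\omega'\le\omega_0'\le-\frac12$ and
\[
\omega\,\omega'+\tau=-\epsilon\,\omega-\epsilon\,(\tau-\tfrac12)\,\omega_0'
\ge-\epsilon\,\omega+\tfrac\epsilon2\,(\tau-\tfrac12)\,,\qquad
\epsilon\,\Lambda\,\omega_0=\epsilon\,\Lambda\,\omega
+\epsilon^2\,\Lambda\,(\tau-\tfrac12)\,.
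\]
So if $\epsilon\,\Lambda\le\frac12$, then (\ref{eq:r}) shows that $r:=R(u)$
satisfies
\begin{equation} \label{eq:rsuper}
\cL\,r\ge-\epsilon^{-1}\,\omega'(u)\,(1-\gamma_\epsilon(\nabla r)^2)-(1+\Lambda)
\qquad\mbox{a.e.\ on }\{r<\infty\}\,.
\end{equation}
We define the continuous, extended real valued function
\[
D(x,t):=\min_{y\in\R^d}\,[\,r(x+y,t)+\gamma_\epsilon^\circ(y)\,]\,.
\]
Let $0<D(x,t)<\infty$, and let $y$ be a minimizer. If $y\ne0$, then
$\gamma_\epsilon(\nabla r(x+y,t))=1$. If $y=0$, then
$\gamma_\epsilon(\nabla r(x,t))\le1$ and $u(x,t)>\frac12$, so that
$\omega'(u)\le-\frac12$. In both cases we have at the point $(x+y,t)$ that
\begin{equation} \label{eq:foot}
\gamma_\epsilon(\nabla r)\le1\,,\qquad
(-\omega'(u)-\tfrac12)\,(1-\gamma_\epsilon(\nabla r)^2)\ge0\,.
\end{equation}

{\it Step 2: an integral inequality for $D$.} We claim that for all nonnegative
$\zeta\in C^1_c((0,T))$ and $\Xi\in C^1_c((0,2))$
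\begin{equation} \label{eq:Dineq}
-\int_{\Omega_T}\zeta\,\Xi'(D)\le\int_{\Omega_T}\zeta
\left[\left(-\Xi'(D)-\tfrac1{2\epsilon}\,\Xi(D)\right)_+
+(1+\Lambda)\,\Xi(D)\right]+\|\Xi\|_{L^1}\,\|\zeta'\|_{L^1}\,.
\end{equation}
Let $(y_i)$ be dense in $\R^d$, $r_i:=r(\cdot+y_i,\cdot)+\gamma_\epsilon^\circ(y_i)$
and $D_k:=\min_{i\le k}r_i$. By Dini's theorem, $\min\{D_k,2\}\to\min\{D,2\}$
locally uniformly. If $E_i$ is the set on which $i$ is the first index with
$r_i=D_k$, then
\begin{equation} \label{eq:Kato}
\cL\,D_k\ge\sum_{i\le k}\one_{E_i}\,\cL\,r_i\qquad\mbox{weakly in }\{D_k<\infty\}\,.
\end{equation}
This is Kato's inequality, and it follows by induction from the case of two
functions. There one tests the inequalities for $r_1$ and $r_2$ with
$\varphi\,(1-\vartheta)$ and $\varphi\,\vartheta$, where $\varphi\ge0$ and
$\vartheta=\min\{j\,(r_1-r_2)_+,1\}$. One adds them, drops the term containing
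$\nabla\vartheta$ by the monotonicity of $A'_\epsilon$, and lets $j\to\infty$.

Consider the triples $(x,t,y_i)$ with $(x,t)\in E_i$,
$t\in\operatorname{supp}\zeta$ and $D_k(x,t)\in\operatorname{supp}\Xi$. As
$k\to\infty$, they accumulate only at triples for which $0<D<2$ and $y$ is a
minimizer. Now $u$ and $\nabla r$ are continuous, and $\omega'$ is bounded on
compact subsets of $[-1,s_\epsilon)$. So (\ref{eq:foot}) holds at the points
$(x+y_i,t)$ up to an error $o(1)$, which is uniform as $k\to\infty$. We write
$G_k:=\gamma_\epsilon(\nabla D_k)^2$ and test (\ref{eq:Kato}) with
$\zeta\,\Xi(D_k)$. With (\ref{eq:rsuper}) and $\widehat\Xi(\tau):=\int_0^\tau\Xi$
we obtain
\[
\int_{\Omega_T}\zeta\,\Xi'(D_k)\,G_k-\zeta'\,\widehat\Xi(D_k)
\ge\int_{\Omega_T}\zeta\,\Xi(D_k)
\left[\tfrac1{2\epsilon}\,(1-G_k)-(1+\Lambda)\right]-o(1)\,.
\]
On the left we insert $G_k=1-(1-G_k)$. As $-o(1)\le1-G_k\le1$ on the relevant
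set, the claim follows for $k\to\infty$.

{\it Step 3: conclusion.} For $\epsilon<\rho\le1$ and $\tau\ge0$ let
\[
\Xi(\tau):=(1-\tau/\rho)_+^2-(1-\tau/\epsilon)_+^2\,,\qquad
\psi_\rho(\tau):=2\,\rho^{-2}\,(\rho-\tau)_+\,.
\]
By approximation, (\ref{eq:Dineq}) holds for this $\Xi$, with the integrals
taken over $\{D>0\}$. We have $0\le\Xi\le1$, $\|\Xi\|_{L^1}\le\rho$ and
\[
-\Xi'=\psi_\rho-\psi_\epsilon
\le\tfrac2\rho\left[(1-\tau/\rho)_+-(1-\tau/\epsilon)_+\right]
\le\tfrac2\rho\,\sqrt\Xi\le\tfrac1{2\epsilon}\,\Xi+2\,\epsilon\,\rho^{-2}\,.
\]
By (\ref{eq:Rlow}) and (\ref{eq:two}), and as $\frac\pi3>1$, it holds for
$t\ge\epsilon$ that $D\ge\epsilon$ on $\{u=1\}$. Hence
$\{0<D<\epsilon\}\subset\{\frac12<u<1\}$ for these times, and (\ref{eq:layer})
bounds the integral of $\psi_\epsilon(D)$ by $C$. We choose $0\le\zeta\le1$ with
$\|\zeta'\|_{L^1}\le2$ and $\zeta=1$ outside a set of measure $\rho$. As
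$\psi_\rho\ge\rho^{-1}$ on $(0,\frac\rho2]$, we arrive at
\begin{equation} \label{eq:Dvol}
\limsup_{\epsilon\to0}\,|\{(x,t)\in\Omega_T:0<D\le\tfrac\rho2\}|\le C\,\rho\,.
\end{equation}
If $x$ lies in the tube in (\ref{eq:tube}), $t\ge\epsilon$ and $u(x,t)=1$, then
$0<D(x,t)\le2\,\epsilon+C\,\rho$. So (\ref{eq:Dvol}), with a multiple of $\rho$ in
place of $\rho$, bounds this part of the tube. The part where $u=-1$ is treated
by passing to $-u$ and $-f$, and $\{|u|<1\}$ has measure $O(\epsilon)$. For $\rho$
bounded away from zero, (\ref{eq:tube}) is trivial.
\end{proof}

\begin{cor} \label{cor:dens}
For a.e.\ $t$ the measure $\mu_t$ satisfies (\ref{eq:dens}).
\end{cor}
\begin{proof}
Fix $\delta\in(0,1)$ and divide $\Omega$ into equal closed cubes of diameter
$\rho$. Call a cube $Q$ light at time $t$ if $\mu_t(Q)<\delta\,\rho^{d-1}$. The set
\[
N_\rho(t):=\{x:\mu_t(B_{2\rho}(x))<\delta\,\rho^{d-1}\}
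\]
lies in the interior $O$ of the union of the light cubes. Let
$\rho\,X_\epsilon(t)$ be the volume of the tube of radius $2\,\rho$ around
$\{|u_\epsilon(\cdot,t)|\le1-\delta\}$. At most $C\,X_\epsilon(t)\,\rho^{1-d}$ cubes
meet this set. For small $\epsilon$, a light cube satisfies
$\int_Q\beta_\epsilon^2\dx\le2\,\delta\,\rho^{d-1}$. Where $|u|>1-\delta$ we have
$\beta_\epsilon^2\le2\,\delta\,\epsilon^{-1}\,\one_{\{|u|<1\}}$. Together with
(\ref{eq:layer}) this gives
\[
\int_O\beta_\epsilon^2\dx\le C\,\delta\,(X_\epsilon(t)+K_\epsilon(t))\,.
\]
Along any subsequence for which $K_\epsilon(t)$ is bounded, (\ref{eq:Modica})
implies that $\mu_t(O)\le\liminf\int_O\beta_\epsilon^2\dx$. Hence
$\mu_t(N_\rho(t))\le C\,\delta\,\liminf_{\epsilon\to0}(X_\epsilon(t)+K_\epsilon(t))$.
By Fatou's lemma, (\ref{eq:tube}) and (\ref{eq:bounds}) it follows that
$\int_0^T\mu_t(N_\rho(t))\dt\le C\,\delta$. A point at which (\ref{eq:dens}) fails
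belongs to $N_\rho(t)$ for all small $\rho$. By Fatou's lemma again, these points
have $\mu$ measure at most $C\,\delta$, and $\delta$ was arbitrary.
\end{proof}

\section{Integer Multiplicity} \label{sec:4}
We denote the reduced boundary by $\partial^*$, and refer to \cite{AFP00} for the
properties of sets of finite perimeter that are used below.

\begin{thm} \label{thm:int}
For a.e.\ $t\in(0,T)$ there are a countably $(d-1)$-rectifiable set $\Gamma_t$,
with unit normal $\nu$, and a function $\theta:\Gamma_t\to\{1,2,\ldots\}$ such
that
\begin{equation} \label{eq:int}
\mu_t=\cPsi\,\theta\,\gamma(\nu)\,\Hd\llcorner\Gamma_t\,.
\end{equation}
Up to $\Hd$ null sets, $\partial^*\Omega_+(t)$ is the subset of $\Gamma_t$ on which
$\theta$ is odd.
\end{thm}
\begin{proof}
{\it Step 1: rectifiability.} Fix $t>0$ such that Corollary~\ref{cor:dens}
applies, (\ref{eq:ell}) holds at time $t$ for all $\epsilon$, and
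$\liminf K_\epsilon(t)<\infty$. We pass to a subsequence along which
$K_\epsilon(t)$ is bounded and the images of $\alpha_\epsilon^2\dx$ under
$x\mapsto(x,p_\epsilon,z_\epsilon)$ converge. Their limit is a measure on
$\Omega\times\Sigma$. By (\ref{eq:Modica}) its marginal on $\Omega$ is at most
$\mu_t$. So it has the form $\pi_x\otimes\mu_t$, with $\pi_x$ of mass at most one,
and $S_\epsilon\dx\wto(I-M)\,\mu_t$. As
$|\nabla\,.\,S_\epsilon|\le C\,\epsilon^{-\frac12}\,|H_\epsilon|\,\alpha_\epsilon$, we
may assume that $|\nabla\,.\,S_\epsilon|\dx$ converges to a finite measure
$\mu'\ll\mu_t$.

By Corollary~\ref{cor:rect} and Lemma~\ref{lem:rank}, $\mu_t$ has a positive
density with respect to $\Hd\llcorner\Gamma_t$, where $\Gamma_t$ is rectifiable, and
the $\pi_x$ are probability measures. We change their signs as in
Lemma~\ref{lem:rank}, which does not affect the averages of even functions of
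$(p,z)$. It follows that $\beta_\epsilon^2-\alpha_\epsilon^2\wto0$, and then
(\ref{eq:Modica}) gives $\alpha_\epsilon-\beta_\epsilon\to0$ in $L^2(\Omega)$. As
$|\nabla\chi(t)|\le C\,\mu_t$, we also have $\partial^*\Omega_+(t)\subset\Gamma_t$ up
to a null set.

{\it Step 2: blow-up in adapted coordinates.} At $\mu_t$-a.e.\ point $x_0$ the
following holds. The measure $\mu_t$ has the tangent plane $\nu^\perp$ and a
density, which we write as $m\,\gamma(\nu)$. The point $x_0$ is a Lebesgue point
of $x\mapsto\av{\varphi}$ for all even continuous $\varphi$, (\ref{eq:face})
holds at $x_0$, and $\mu'(B_\rho(x_0))=O(\rho^{d-1})$. The blow-ups of
$2\,\chi(t)-1$ converge to a function $u_\infty$ that equals $1$ or $-1$ on each
side of $\nu^\perp$, with different signs if and only if
$x_0\in\partial^*\Omega_+(t)$. We have to show that $m/\cPsi$ is an integer of the
correct parity.

Fix $\delta\in(0,1)$ and $z_0\in\partial\gamma(\nu)$. We choose linear coordinates
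$x=(x',x_d)$, centred at $x_0$, in which $z_0$ is the last basis vector and
$x_d=(x-x_0)\,.\,\nu/\gamma(\nu)$. Normals $p$ transform as covectors, and $z$ as a
vector. All our relations keep their form, with transformed norms. As
$z_0\,.\,\nu=\gamma(\nu)$, the limit of $e_\epsilon\dx$ has the density $m$ at the
origin in the new coordinates.

By (\ref{eq:face}), on $\operatorname{supp}\pi_{x_0}$ we have $p=(p',1)$ and
$z=(z',1)$. Moreover, every such $p'$ annihilates every such $z'$, because
$p\,.\,z=1$ even if $p$ and $z$ come from different pairs. So we can choose the
coordinates $x'=(a,b)$ such that
\[
p=(p_a,0,1)\,,\qquad z=(0,z_b,1)\qquad\mbox{on }\operatorname{supp}\pi_{x_0}\,,
\]
where one of the groups $a$, $b$ may be empty. After a dilation of the variables
$b$ we may assume in addition that
\begin{equation} \label{eq:small}
|p'\otimes z'|\le\delta\qquad\mbox{on }\operatorname{supp}\pi_{x_0}\,.
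\end{equation}

Let $\rho_j\to0$ and $u_j(x):=u_\epsilon(\rho_j\,x,t)$, where $\epsilon$ is taken
sufficiently small in dependence on $j$. Then $u_j$ satisfies (\ref{eq:ell}) with
$\epsilon_j:=\epsilon/\rho_j\to0$ and $H_j:=\rho_j\,H_\epsilon(\rho_j\,\cdot)$. It
also satisfies (\ref{eq:two}) with $\epsilon_j$ and an error $o(1)$. We mark all
the quantities that belong to $u_j$ with the index $j$. With
$\sigma:=m\,\Hd\llcorner\{x_d=0\}$, Step~1 and (\ref{eq:layer}) allow us to arrange
that
\begin{equation} \label{eq:bu}
e_j\wto\sigma\,,\qquad\epsilon_j^{-1}\,\one_{\{|u_j|<1\}}\wto2\,\sigma\,,\qquad
\alpha_j^2\,\varphi(p_j,z_j)\wto\av{\varphi}\,\sigma
\end{equation}
for even continuous $\varphi$, the average being taken at $x_0$. We can also
arrange that $u_j-u_\infty$, $\nabla\,.\,S_j$ and
\[
q_j:=(\alpha_j-\beta_j)^2
+\alpha_j^2\left(|p_{j,b}|^2+|z_{j,a}|^2+|z_{j,d}-p_{j,d}|^2\right)
+\epsilon_j\,H_j^2
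\]
tend to zero in $L^1_{\rm loc}(\R^d)$. Here we used that the $L^1$ norm of
$\nabla\,.\,S_j$ on a fixed ball is $O(\rho_j)$.

{\it Step 3: most lines carry nearly the energy $m$.} Let $\phi\in C^1_c((-1,1))$
with $0\le\phi\le1$ and $\phi=1$ on $[-\frac12,\frac12]$, and set
\[
F_j(x'):=\int e_j\,\phi(x_d)\;{\rm d}x_d\,,\qquad
N_j(x'):=\int\alpha_j^2\,p_j'\otimes z_j'\,\phi(x_d)\;{\rm d}x_d\,.
\]
We integrate the first $d-1$ components of $\phi\,\nabla\,.\,S_j$ in $x_d$. As
$|S_j|\le C\,e_j$ tends to zero in $L^1_{\rm loc}$ where $\phi'\ne0$, it follows that
$\nabla F_j-\nabla\,.\,N_j\to0$ in $L^1_{\rm loc}(\R^{d-1})$. By (\ref{eq:bu}),
$F_j\wto m$ and $N_j\wto N:=m\,\av{p'\otimes z'}$. Let $B'_\rho$ denote balls in
$\R^{d-1}$, and let $\eta\in C^1_c(B_1')$, $0\le\eta\le1$, equal one on $B'_{1/2}$.
Then
\[
\nabla\,[\eta\,(F_j-m)]=\nabla\,.\,[\eta\,(N_j-N)]+h_j\,,
\]
where $h_j$ is supported in $B_1'$, is bounded in $L^1$ and tends to zero weakly
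as a measure. We convolve this identity with the gradient of the fundamental
solution of the Laplacian in $\R^{d-1}$. The left hand side becomes
$\eta\,(F_j-m)$. The contribution of $h_j$ tends to zero in $L^1(B_1')$, by
compactness. By the Calder\'on--Zygmund theorem, (\ref{eq:bu}) and
(\ref{eq:small}), the remaining term has weak $L^1$ norm at most
$C_d\,\|\eta\,(N_j-N)\|_{L^1}\le C_d\,\delta\,m$ for large $j$. Here and below $C_d$
depends only on $d$. Hence $|F_j-m|\le C_d\,\delta\,m$ on at least three quarters
of $B'_{1/2}$.

Choose $k_j\to\infty$ with $k_j\,\epsilon_j\to0$ and
$k_j^{d-1}\int_{B_1'\times(-2,2)}q_j\to0$. By Fubini's theorem and Chebyshev's
inequality there are points $x_j'\in B'_{1/2}$ such that the segments
$\ell_j:=\{x_j'\}\times[-1,1]$ satisfy
\begin{gather}
\Big|\int_{\ell_j}\beta_j^2-m\Big|\le C_d\,\delta\,m+o(1)\,,\qquad
\mathcal{H}^1(\ell_j\cap\{|u_j|<1\})\le C_d\,m\,\epsilon_j\,,\label{eq:line1}\\
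\int_{\ell_j\cap\{|x_d|>\frac14\}}\beta_j^2+\int_{\ell_j}|u_j-u_\infty|\to0\,,\qquad
\epsilon_j^{1-d}\int_{B'_{k_j\epsilon_j}(x_j')\times(-2,2)}q_j\to0\,.
\label{eq:line2}
\end{gather}

{\it Step 4: the profile on these lines.} Let $s<1$, and let $x_j\in\ell_j$ with
$|u_j(x_j)|\le s$. Set $U_j(y):=u_j(x_j+\epsilon_j\,y)$ and
$Z_j:=A_j'(\nabla U_j)$. By (\ref{eq:two}), a subsequence of $U_j$ converges
locally uniformly to a Lipschitz function $U$. The second limit in
(\ref{eq:line2}) says that the functions
\[
\gamma_j(\nabla U_j)-\sqrt{1-U_j^2}\,,\quad\nabla_b\,U_j\,,\quad Z_{j,a}\,,\quad
Z_{j,d}-\partial_d\,U_j\,,\quad\nabla\,.\,Z_j+U_j\,\one_{\{|U_j|<1\}}
\]
tend to zero in $L^2_{\rm loc}(\R^d)$. So we may assume that $Z_j\wto Z$ in
$L^2_{\rm loc}$, where $Z$ is bounded, $Z_a=0$ and $Z_d=\partial_d\,U$. The function
$U$ does not depend on $b$, and in the open set $G:=\{|U|<1\}$ it holds that
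\[
\partial_d^2\,U+\nabla_b\,.\,Z_b=-U\,.
\]
Averaging over large balls in the variables $b$ removes the second term. Hence
$\partial_d^2\,U=-U$ in $G$, and in particular $\partial_d\,U$ is continuous there.

As $U_j$ converges uniformly and $\nabla\,.\,Z_j$ converges in $L^2_{\rm loc}(G)$, an
integration by parts shows that
$Z_j\,.\,\nabla U_j\wto Z\,.\,\nabla U=(\partial_d\,U)^2$ in $G$. On the other hand,
$Z_j\,.\,\nabla U_j=\gamma_j(\nabla U_j)^2\to1-U^2$. Thus $(\partial_d\,U)^2=1-U^2$
in $G$. Since $|U(0)|\le s$, there is a $\tau_0$ with $|\tau_0|<\frac\pi2$ such that
\begin{equation} \label{eq:sine}
U(0,\tau)=\pm\sin(\tau-\tau_0)\qquad\mbox{for }|\tau-\tau_0|\le\tfrac\pi2\,.
\end{equation}

{\it Step 5: counting the layers.} Let $s':=\frac12\,(1+s)$. By (\ref{eq:two}) and
(\ref{eq:line2}), for large $j$ all the points of $\ell_j$ with $|u_j|\le s$
satisfy $|x_d|<\frac13$, and beyond these values of $x_d$ the function $u_j$ has
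the sign of $u_\infty$. Let $n_j$ be the number of components of
$\ell_j\cap\{|u_j|<s'\}$ that meet $\{|u_j|\le s\}$. Step~4 applies to every choice
of points $x_j$. Hence, for large $j$, the function $u_j$ passes from $\mp s'$ to
$\pm s'$ on each of these components, and each of them contributes
\[
\int_{-\arcsin s'}^{\arcsin s'}\cos^2\tau\;{\rm d}\tau+o(1)=\cPsi+O(1-s)+o(1)
\]
to $\int_{\ell_j}\beta_j^2$, uniformly over the components. In particular,
$n_j\le C_d\,m$, and $n_j$ is odd if and only if $u_\infty$ changes sign. On the
rest of $\ell_j$ we have $|u_j|>s$, and by (\ref{eq:line1}) this part contributes
at most $C_d\,m\,(1-s)$. Altogether,
\[
|m-\cPsi\,n_j|\le C_d\,m\,(\delta+1-s)+o(1)\,.
\]
Neither $m$ nor the parity of $n_j$ depends on $\delta$ and $s$. Letting
$\delta\to0$ and $s\to1$ completes the proof.
\end{proof}

\section{The Sharp Interface Limit} \label{sec:5}
Let $\widehat g(s):=\int_0^sg$ and $\widetilde g(s):=\int_0^s\sqrt{g'}$. We orient
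$\nu$ in a measurable way, such that it points into $\Omega_+(t)$ on
$\partial^*\Omega_+(t)$.

\begin{thm} \label{thm:main}
Let $d\ge2$ and $T>0$, and let $\gamma_\epsilon$ be arbitrary norms that converge
locally uniformly to a norm $\gamma$. Assume (\ref{eq:g}) and (\ref{eq:data}), and
let $(u_\epsilon,w_\epsilon)$ solve (\ref{eq:PF}) with
$A=\frac12\,\gamma_\epsilon^2$. Then (\ref{eq:conv}) holds along a subsequence, and
\[
w_\epsilon\to w\,,\qquad
\epsilon^{\frac12}\,\gamma_\epsilon(\nabla u_\epsilon)
-\epsilon^{-\frac12}\,\sqrt{2\,\Psi(u_\epsilon)}\to0
\qquad\mbox{in }L^2(\Omega_T)\,,
\]
with $g(w),\widetilde g(w)\in L^2(0,T;H^1(\Omega))$. The limit has the following
properties.
\begin{enumerate}
\item[\rm(i)] For a.e.\ $t$ we have
$\mu_t=\cPsi\,\theta\,\gamma(\nu)\,\Hd\llcorner\Gamma_t$, with $\Gamma_t$ rectifiable
and $\theta$ a positive integer that is odd precisely on $\partial^*\Omega_+(t)$.
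\item[\rm(ii)] There is a measurable family of probability measures $\pi_{x,t}$ on
the triples $(p,z,v)\in\Sigma\times\mathbb{R}$, with averages $\av{\cdot}$, such that
(\ref{eq:face}) holds $\mu$-a.e.\ and $\av{v^2}\in L^1(\mu)$. The function
$\mathcal{V}:=\gamma(\nu)\,\av{v}$ is the normal velocity of the phase boundary:
\begin{equation} \label{eq:transport}
\partial_t\,\chi+\mathcal{V}\,\nu\,.\,\nabla\chi=0\qquad\mbox{in }\Omega_T\,.
\end{equation}
\item[\rm(iii)] The Stefan condition (\ref{eq:Sta}) holds in the sense of
distributions, with the initial value $w_0+\chi(0)$.
\item[\rm(iv)] The Gibbs--Thomson law with kinetic undercooling holds: for a.e.\
$t$ and all $X\in C^1(\Omega;\R^d)$
\begin{equation} \label{eq:GT}
\int_\Omega(I-\av{p\otimes z}):\nabla X\dmu_t
=-\int_\Omega\av{v\,p}\,.\,X\dmu_t+\int_\Omega\chi\,\nabla\,.\,(g(w)\,X)\dx\,.
\end{equation}
\item[\rm(v)] For all $\phi\in C^2(\Omega\times[0,T])$ with $\phi\ge0$ and
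$\phi(\cdot,T)=0$ it holds that
\begin{align}
&\int_{\Omega_T}\phi\,\av{v^2}\dmu
+\int_{\Omega_T}\phi\,|\nabla\widetilde g(w)|^2\dx\dt
\le\int_\Omega\phi(\cdot,0)\,({\rm d}\mu_0+\widehat g(w_0)\dx)\nonumber\\
&\qquad+\int_{\Omega_T}\partial_t\phi+\av{v\,z}\,.\,\nabla\phi\dmu
+\int_{\Omega_T}\widehat g(w)\,(\partial_t\phi+\Delta\,\phi)\dx\dt\,.
\label{eq:Brakke}
\end{align}
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) is Theorem~\ref{thm:int}. The convergence of $w_\epsilon$ follows from
(\ref{eq:wrep}) and (\ref{eq:conv}), and (iii) is then immediate. By
(\ref{eq:PFa}) we have
\begin{equation} \label{eq:ghat}
\partial_t\,\widehat g(w_\epsilon)-\Delta\,\widehat g(w_\epsilon)
+|\nabla\widetilde g(w_\epsilon)|^2=-f\,\partial_t u_\epsilon\,.
\end{equation}
Moreover, $\|w_\epsilon(t)\|_{L^1}\le\|w_0\|_{L^1}
+\|\partial_tP(u_\epsilon)\|_{L^1(\Omega_T)}\le C$. Hence (\ref{eq:ghat}) and
(\ref{eq:bounds}) bound $\widetilde g(w_\epsilon)$, and with it $g(w_\epsilon)$, in
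$L^2(0,T;H^1(\Omega))$. So these functions converge weakly in this space to
$\widetilde g(w)$ and $g(w)$.

Consider the images of $\alpha_\epsilon^2\dx\dt$ under
$(x,t)\mapsto(x,t,p_\epsilon,z_\epsilon,v_\epsilon)$. As
$\alpha_\epsilon^2\,v_\epsilon^2\le\epsilon\,|\partial_t u|^2$, their second moments
in $v$ are bounded. A subsequence therefore converges when tested with continuous
functions of at most linear growth in $v$, and the second moment is lower
semicontinuous. By (\ref{eq:Modica}) the limit has the form
$\pi_{x,t}\otimes\mu$, where $\pi_{x,t}$ is a measure on $\Sigma\times\R$ of mass at
most one. We have
\[
H_\epsilon\,\nabla u_\epsilon=\alpha_\epsilon^2\,v_\epsilon\,p_\epsilon
+g(w_\epsilon)\,\nabla P(u_\epsilon)\,.
\]
We test (\ref{eq:stress}) with a vector field, integrate the last term by parts,
and pass to the limit. This gives (\ref{eq:GT}), at first integrated in time, and
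then for a.e.\ $t$. As $|g(w_\epsilon)\,\nabla P(u_\epsilon)|\le C\,e_\epsilon$, the
right hand side of (\ref{eq:GT}) is given by a measure that is absolutely
continuous with respect to $\mu_t$.

By Corollaries~\ref{cor:dens} and \ref{cor:rect} we thus have
$\av{p\otimes z}\,\nu=\nu$ $\mu$-a.e. So Lemma~\ref{lem:rank} shows that the
$\pi_{x,t}$ are probability measures. It also gives (\ref{eq:face}), once we have
replaced $(p,z,v)$ by $(-p,-z,-v)$ wherever $z\,.\,\nu<0$. This does not change
the averages of $p\otimes z$, $v\,p$, $v\,z$ and $v^2$. In particular,
$\beta_\epsilon^2-\alpha_\epsilon^2\wto0$, and integrating (\ref{eq:Modica}) in
time yields $\alpha_\epsilon-\beta_\epsilon\to0$ in $L^2(\Omega_T)$.

In the sum of (\ref{eq:locE}) and (\ref{eq:ghat}) the term $f\,\partial_t u$
cancels. Testing this sum with $\phi$ and using lower semicontinuity gives (v).

It remains to prove (\ref{eq:transport}). By (\ref{eq:locE}) and
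(\ref{eq:bounds}), the space-time divergence of $(\av{v\,z},1)\,\mu$ is a measure.
The bounds for $\nabla P(u)$ and $\partial_tP(u)$ stated before (\ref{eq:conv})
show that $\chi\in BV(\Omega_T)$, with $|(\nabla\chi,\partial_t\chi)|\ll\mu$. The
measure $(\nabla\chi,\partial_t\chi)$ is carried by countably many $C^1$
hypersurfaces in space-time, and is normal to them. Hence Lemma~\ref{lem:tan}
yields $\partial_t\chi+\av{v\,z}\,.\,\nabla\chi=0$. Finally, $\nabla\chi$ is parallel
to $\nu$, and $\av{v\,z}\,.\,\nu=\gamma(\nu)\,\av{v}$ by (\ref{eq:face}).
\end{proof}

\begin{cor} \label{cor:exist}
For every norm $\gamma$, every set $E\subset\Omega$ of finite perimeter and every
$w_0\in H^1(\Omega)$ there is a solution of (\ref{eq:St}) in the sense of
{\rm(i)--(v)} with $\Omega_+(0)=E$ and
$\mu_0=\cPsi\,\gamma(\nu)\,\Hd\llcorner\partial^*E$. If $g=0$, then it satisfies
Brakke's inequality
\[
\int_\Omega\phi\dmu_t\,\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int_\Omega
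\partial_t\phi+\av{v\,z}\,.\,\nabla\phi-\av{v^2}\,\phi\dmu_t\dt
\]
for all $0\le t_1<t_2\le T$ and all nonnegative $\phi\in C^1(\Omega\times[0,T])$.
\end{cor}
\begin{proof}
We take $\gamma_\epsilon=\gamma$ and the usual recovery sequence for
$\mathcal{E}_\gamma$, cf.\ \cite{Bouchitte90}. That is, we approximate $E$ by smooth
sets and compose the truncated sine profile with their signed
$\gamma^\circ$-distance functions. Then $u_{\epsilon,0}\to2\,\one_E-1$ and
$\mathcal{E}_\gamma(u_{\epsilon,0})\to\cPsi\int_{\partial^*E}\gamma(\nu)\dH$, which
identifies $\mu_0$ by lower semicontinuity. For $g=0$ we integrate
(\ref{eq:locE}) over $(t_1,t_2)$, and recall that (\ref{eq:conv}) holds for every
$t$.
\end{proof}

\begin{rem} \label{rem:av}
By (\ref{eq:face}), the normal $p$ can only fluctuate within a flat part of
$\{\gamma=1\}$, as it does in (\ref{eq:stair}). If $\nu/\gamma(\nu)$ is an extreme
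point of $\{\gamma\le1\}$, as is the case on facets, then $p=\nu/\gamma(\nu)$. If
$\gamma$ is differentiable at $\nu$, then $z=\gamma'(\nu)$. In either case, and
hence always for $d=2$, the stress in (\ref{eq:GT}) takes the classical form
$\cPsi\,\theta\,(\gamma(\nu)\,I-\nu\otimes\av{z})\,\Hd\llcorner\Gamma_t$. If $\gamma$
is both $C^1$ and strictly convex, then $v$ may be replaced by
$\mathcal{V}/\gamma(\nu)$, and all the averages disappear.
\end{rem}

We finally check that (\ref{eq:GT}) contains the usual crystalline law, in every
dimension and for every norm.

\begin{lem} \label{lem:regular}
Let $t$ be a time at which {\rm(i)}, (\ref{eq:face}) and (\ref{eq:GT}) hold, and let
$O\subset\Omega$ be open. Assume that $\theta=1$ on $\Gamma_t\cap O$, and that there
is a Lipschitz vector field $z_0$ on $\Gamma_t\cap O$ with
$z_0\in\partial\gamma(\nu)$ a.e. Then $\bar z:=\av{z}\in\partial\gamma(\nu)$, and for
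all $\psi\in C^1_c(O)$
\begin{equation} \label{eq:BNP}
\int_{\Gamma_t}\left[\psi\,\nabla_s\,.\,z_0-(\bar z-z_0)\,.\,\nabla\psi\right]
\gamma(\nu)\dH
=-\int_{\Gamma_t}\psi\left[\frac{\mathcal{V}}{\gamma(\nu)}+\frac{g(w)}{\cPsi}\right]
\gamma(\nu)\dH\,.
\end{equation}
\end{lem}
\begin{proof}
As $(I-\av{p\otimes z})\,\nu=0$, only the tangential derivative $\nabla_sX$ enters
(\ref{eq:GT}). By mollification we may therefore take $X=\psi\,z_0$. At a.e.\
$x\in\Gamma_t\cap O$, and for every $p$ in the support of $\pi_{x,t}$, the function
$y\mapsto p\,.\,z_0(y)$ attains its maximum $1$ at $y=x$. So its tangential
derivative vanishes there, and $\av{p\otimes z}:\nabla_sz_0=0$. Since
$p\,.\,z_0(x)=1$, it follows that
\[
(I-\av{p\otimes z}):\nabla_sX=\psi\,\nabla_s\,.\,z_0+(z_0-\bar z)\,.\,\nabla\psi\,,
\qquad\av{v\,p}\,.\,X=\psi\,\av{v}\,.
\]
By the Gauss--Green formula, the last term in (\ref{eq:GT}) equals
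$-\int_{\Gamma_t}\psi\,g(w)\,\gamma(\nu)\dH$, with $g(w)$ understood as a trace.
\end{proof}

The left hand side of (\ref{eq:BNP}) is the definition in \cite{BNP01} of the
tangential divergence of $\bar z$. Hence (\ref{eq:BNP}) is precisely
(\ref{eq:Stb}), with the Cahn--Hoffman field $\bar z$.

\begin{rem} \label{rem:open}
We do not know whether the averages in (\ref{eq:GT}) and (\ref{eq:Brakke}) can
always be replaced by products of averages, and we make no claim about
uniqueness. The bound on $g$ is used in Lemmas~\ref{lem:two} and \ref{lem:tube}. So
the unbounded law $g(w)=w$, the Cahn--Hilliard models of \cite{BGN13} and domains
with a boundary are not covered by Theorem~\ref{thm:main}.
\end{rem}

\begin{thebibliography}{99}\small
\bibitem{Allard86} W.~K. Allard, An integrality theorem and a regularity theorem
for surfaces whose first variation with respect to a parametric elliptic
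integrand is controlled, Proc. Sympos. Pure Math. 44 (1986), 1--28.
\bibitem{AFP00} L. Ambrosio, N. Fusco and D. Pallara, Functions of Bounded
Variation and Free Discontinuity Problems, Oxford University Press, 2000.
\bibitem{AndrewsX19} B. Andrews and C. Xiong, Gradient estimates via two-point
functions for elliptic equations on manifolds, Adv. Math. 349 (2019).
\bibitem{ADMS26} C.~A. Antonini, A. De Rosa, M. Morini and S. Stuvard, Elliptic
regularization for anisotropic mean curvature flow, arXiv:2611.27789.
\bibitem{ADHR19} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler,
Dimensional estimates and rectifiability for measures satisfying linear PDE
constraints, Geom. Funct. Anal. 29 (2019), 639--658.
\bibitem{BGN13} J.~W. Barrett, H. Garcke and R. N\"urnberg, On the stable
discretization of strongly anisotropic phase field models with applications to
crystal growth, arXiv:1208.1147.
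\bibitem{BGN14} J.~W. Barrett, H. Garcke and R. N\"urnberg, Stable phase field
approximations of anisotropic solidification, IMA J. Numer. Anal. 34 (2014),
1289--1327.
\bibitem{BellettiniN00} G. Bellettini and M. Novaga, Approximation and comparison
for nonsmooth anisotropic motion by mean curvature in $\R^N$, Math. Models Methods
Appl. Sci. 10 (2000), 1--10.
\bibitem{BNP01} G. Bellettini, M. Novaga and M. Paolini, On a crystalline
variational problem, Part I, Arch. Ration. Mech. Anal. 157 (2001), 165--191.
\bibitem{Bouchitte90} G. Bouchitt\'e, Singular perturbations of variational
problems arising from a two-phase transition model, Appl. Math. Optim. 21 (1990),
289--314.
\bibitem{Brakke78} K.~A. Brakke, The Motion of a Surface by its Mean Curvature,
Princeton University Press, 1978.
\bibitem{Brezis73} H. Brezis, Op\'erateurs maximaux monotones et semi-groupes de
contractions dans les espaces de Hilbert, North-Holland, 1973.
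\bibitem{CMNP19} A. Chambolle, M. Morini, M. Novaga and M. Ponsiglione, Existence
and uniqueness for anisotropic and crystalline mean curvature flows, J. Amer.
Math. Soc. 32 (2019), 779--824.
\bibitem{CMP17} A. Chambolle, M. Morini and M. Ponsiglione, Existence and
uniqueness for a crystalline mean curvature flow, Comm. Pure Appl. Math. 70
(2017), 1084--1114.
\bibitem{DDG18} G. De Philippis, A. De Rosa and F. Ghiraldin, Rectifiability of
varifolds with locally bounded first variation with respect to anisotropic
surface energies, Comm. Pure Appl. Math. 71 (2018), 1123--1148.
\bibitem{DGPR26} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler,
Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and
the anisotropic Michael--Simon inequality, arXiv:2609.34573.
\bibitem{DeRosaP25} A. De Rosa and A. Pigati, Anisotropic min-max via phase
transitions, preprint, 2025.
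\bibitem{ElliottS96} C.~M. Elliott and R. Sch\"atzle, The limit of the anisotropic
double-obstacle Allen--Cahn equation, Proc. Roy. Soc. Edinburgh Sect. A 126
(1996), 1217--1234.
\bibitem{ESS92} L.~C. Evans, H.~M. Soner and P.~E. Souganidis, Phase transitions
and generalized motion by mean curvature, Comm. Pure Appl. Math. 45 (1992),
1097--1123.
\bibitem{FT26} B. Firester and R. Tsiamis, The anisotropic Michael--Simon
inequality, arXiv:2608.31164.
\bibitem{GarckeS11} H. Garcke and S. Schaubeck, Existence of weak solutions for the
Stefan problem with anisotropic Gibbs--Thomson law, Adv. Math. Sci. Appl. 21
(2011), 255--283.
\bibitem{GOS06} Y. Giga, T. Ohtsuka and R. Sch\"atzle, On a uniform approximation
of motion by anisotropic curvature by the Allen--Cahn equations, Interfaces Free
Bound. 8 (2006), 317--348.
\bibitem{GigaP18} Y. Giga and N. Po\v{z}\'ar, Approximation of general facets by
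regular facets with respect to anisotropic total variation energies and its
application to crystalline mean curvature flow, Comm. Pure Appl. Math. 71 (2018),
1461--1491.
\bibitem{GigaR02} Y. Giga and P. Rybka, Quasi-static evolution of 3-D crystals
grown from supersaturated vapor, Differential Integral Equations 15 (2002), 1--15.
\bibitem{HT00} J.~E. Hutchinson and Y. Tonegawa, Convergence of phase interfaces in
the van der Waals--Cahn--Hilliard theory, Calc. Var. Partial Differential
Equations 10 (2000), 49--84.
\bibitem{Ilmanen93} T. Ilmanen, Convergence of the Allen--Cahn equation to Brakke's
motion by mean curvature, J. Differential Geom. 38 (1993), 417--461.
\bibitem{Kobayashi93} R. Kobayashi, Modeling and numerical simulations of dendritic
crystal growth, Phys. D 63 (1993), 410--423.
\bibitem{LSU68} O.~A. Lady\v{z}enskaja, V.~A. Solonnikov and N.~N. Ural'ceva, Linear
and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., 1968.
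\bibitem{LSU22} T. Laux, K. Stinson and C. Ullrich, Diffuse-interface approximation
and weak-strong uniqueness of anisotropic mean curvature flow, arXiv:2212.11939.
\bibitem{Luckhaus90} S. Luckhaus, Solutions for the two-phase Stefan problem with
the Gibbs--Thomson law for the melting temperature, European J. Appl. Math. 1
(1990), 101--111.
\bibitem{Mattila95} P. Mattila, Geometry of Sets and Measures in Euclidean Spaces,
Cambridge University Press, 1995.
\bibitem{Modica85} L. Modica, A gradient bound and a Liouville theorem for
nonlinear Poisson equations, Comm. Pure Appl. Math. 38 (1985), 679--684.
\bibitem{Soner95} H.~M. Soner, Convergence of the phase-field equations to the
Mullins--Sekerka problem with kinetic undercooling, Arch. Rational Mech. Anal. 131
(1995), 139--197.
\bibitem{Taylor78} J.~E. Taylor, Crystalline variational problems, Bull. Amer.
Math. Soc. 84 (1978), 568--588.
\bibitem{Tonegawa03} Y. Tonegawa, Integrality of varifolds in the singular limit of
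reaction-diffusion equations, Hiroshima Math. J. 33 (2003), 323--341.
\end{thebibliography}
\end{document}
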